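\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\T{{\mathbb T}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\ve{\varepsilon}
\def\dd{\mathrm{d}}
\def\Im{\operatorname{Im}}
\def\Var{\operatorname{Var}}
\def\rem{\noindent{\bf Remark. }}

\title{Random disks and the flip chain on triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the relaxation time and the mixing time of the edge flip chain on triangulations of the sphere with $n$ vertices are at least a constant times $n^{3/2}/\log n$. The lower bound $n^{5/4}$ obtained by Budzinski is therefore not sharp. Our slowly varying observable is built from cross-ratios of vertices, in a conformal structure attached to the triangulation. We bound its Dirichlet form by applying Stokes' formula in the space of metric ribbon graphs. To show that it has fluctuations of order one, we use the fact that the components left unexplored by a Brownian path on the surface are independent random disks, conditionally on their perimeters and volumes.
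\end{abstract}

\section{Introduction}

Random triangulations of the sphere have served as a discrete model of two-dimensional gravity since the 1980s. From the beginning they have been simulated by a very simple Markov chain, see for instance \cite{KKM}. At each step, one picks an edge uniformly at random and \emph{flips} it, that is, replaces it by the other diagonal of the quadrangle formed by the two adjacent triangles. The equilibrium of this chain is now well understood. In particular, a uniform triangulation with $n$ vertices, with distances divided by $n^{1/4}$, converges to a multiple of the Brownian map \cite{LG13}.

Much less is known about the time needed to reach equilibrium. Budzinski \cite{Bud} proved that it is at least of order $n^{5/4}$. His argument is metric: a cycle of length $o(n^{1/4})$ separating two large regions is atypical, and each unit increase of its length takes about $n$ steps. The same exponent appears in the work of Caraceni and Stauffer \cite{CS} on flips of quadrangulations, where the spectral gap is shown to lie between constant multiples of $n^{-11/2}$ and $n^{-5/4}$. To the best of our knowledge, the exponent $5/4$ has not been improved, and it has remained open whether it is the true one. For triangulations of a convex polygon, which have no inner vertices and are encoded by trees, a lower bound of order $n^{3/2}$ is classical \cite{MRS}.

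The purpose of this article is to show that $5/4$ is not the true exponent on the sphere. As in \cite{Bud}, triangulations may have loops and multiple edges, and an edge that has the same triangle on both sides is left unchanged when it is picked. Let $\gamma_n$ be the spectral gap of the flip chain on isomorphism classes of triangulations with $n$ vertices (see Section \ref{sec:flip}).

\begin{theorem}\label{main}
There is a constant $C$ such that, for every $n\geq 4$,
$$\gamma_n\leq C\,\frac{\log n}{n^{3/2}}.$$
Consequently there is a constant $c>0$ such that, for all large $n$, the mixing time of the flip chain on rooted or on unrooted triangulations with $n$ vertices is at least $c\,n^{3/2}/\log n$.
\end{theorem}

We expect $3/2$ to be the correct exponent, but we prove no upper bound on the mixing time.

The proof replaces distances by conformal invariants. Let $T$ be a uniform triangulation with vertices labeled $1,\ldots,n$, and assign independent exponential variables $\ell_e$ with mean $1$ to its edges. We write $\P_n$ for the law of $(T,\ell)$. Following Strebel \cite{Str} and Kontsevich \cite{Kon}, we thicken each edge $e$ into an infinite flat strip of width $\ell_e$ and glue these strips along their sides. The result is a copy of the Riemann sphere, in which the vertices become points $z_1,\ldots,z_n$. We always choose the coordinate $z$ so that $(z_1,z_2,z_3)=(0,1,\infty)$, and then $f:=z_4$ is a cross-ratio of four uniform vertices. If $w=x+iy$ is the flat coordinate in the strips, we set
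\begin{equation}\label{defJ}
q=-\frac1\pi\,\frac{f(f-1)}{z(z-1)(z-f)}\,\dd z^2=Q\,\dd w^2,\qquad J=\int|Q|^2\,\dd x\,\dd y.
\end{equation}
We will see that $J$ plays the role of the squared norm of the gradient of $f$ with respect to $\ell$.

\begin{theorem}\label{energy}
There is a constant $C$ such that, for every $n\geq4$ and every nonnegative measurable function $\lambda$ on $\C$,
$$\E_n[\lambda(f)\,J]\leq\frac{C}{\sqrt n}\int_\C\lambda(\xi)\,\dd^2\xi.$$
\end{theorem}

A flip amounts to letting one width decrease to $0$ and then opening a strip in the other direction. Theorem \ref{energy} therefore suggests that cross-ratios need about $\sqrt n$ flips per edge to move. This does not yet give Theorem \ref{main}, because the chain does not know the labels. We have to average over the choice of the vertices, and such an average might be asymptotically deterministic. This would happen, for instance, if the points $z_v$ became equidistributed on a round sphere. The next result rules out any such behavior. By the \emph{$\ve$-cap} at a point we mean the ball of radius $\ve$ for the chordal distance.

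\begin{theorem}\label{bubbles}
Let $\ve>0$ and let $\alpha_1,\alpha_2,\alpha_3\geq0$ with $\alpha_1+\alpha_2+\alpha_3<1$. Then
$$\liminf_{n\to\infty}\P_n\big(\hbox{for }i=1,2,3,\hbox{ the $\ve$-cap at $z_i$ contains at least $\alpha_in$ vertices}\big)>0.$$
\end{theorem}

The idea behind Theorem \ref{bubbles} comes from Le Gall's work on Brownian disks \cite{LG19}. There, disks are found inside the random sphere as the components of the complement of a metric ball, and given their perimeters and volumes they are independent Brownian disks \cite[Theorem 3]{LG19}. Moreover, a disk with a large volume whose boundary is small in the ambient space looks like a sphere, with the boundary glued into one point. We use both observations in their discrete form, with smallness understood in the conformal sense. The metric ball is replaced by the set of triangles visited by a Brownian motion on the surface. By conformal invariance, this set has a positive probability of cutting out a disk that lies in a small cap. We then replace this disk by one with a much larger volume, at a bounded cost in probability. The discrete Markov property that we need is that of Angel's peeling process \cite{Ang}. Peeling along a random walk was introduced by Benjamini and Curien \cite{BC}, and peeling along a conformally invariant curve by Curien \cite{Cur}.

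Theorem \ref{energy} has a different origin. On a K\"ahler manifold, the energy of a holomorphic map to the sphere is a topological quantity, a fact used to bound eigenvalues in \cite{YY,BLY}. In our setting, $J$ is a multiple of the Poisson bracket of the real and imaginary parts of $f$, for the Poisson structure of \cite{Kon}. This is a form of Riemann's bilinear relations, and related identities appear in \cite{BK,Dum}. Stokes' formula then reduces the expectation in Theorem \ref{energy} to a count of microscopic bottlenecks separating two pairs of vertices, and their expected number is $O(n^{-1/2})$. Each bottleneck contributes through a twist of the kind studied in \cite{ABC}. We give direct proofs of these facts.

The paper proceeds as follows. Section \ref{sec:prelim} collects what we need about triangulations. In Section \ref{sec:conf}, we define the conformal structure and compute the derivatives of $f$. Theorems \ref{energy}, \ref{bubbles} and \ref{main} are proved in Sections \ref{sec:energy}, \ref{sec:disks} and \ref{sec:gap} respectively. Two deterministic estimates are postponed to the appendices.

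\tableofcontents

\bigskip
\noindent{\large\bf Main notation}

\medskip
\noindent\begin{tabular}{ll}
$\T_n$ & triangulations of the sphere with vertices labeled $1,\ldots,n$ (Sect.~\ref{sec:flip})\\
$T^e$, $D(T)$ & $T$ with the edge $e$ flipped, maximal degree of $T$ (Sect.~\ref{sec:flip})\\
$t_{m,p}$, $\bar t_{m,p}$ & number of triangulations of the $p$-gon, and its normalization (Sect.~\ref{sec:count})\\
$\Gamma$ & dual graph of $T$ (Sect.~\ref{sec:strips})\\
$S_e$, $C_v$, $P_v$ & strip of $e$, half-cylinder of $v$ and its circumference (Sect.~\ref{sec:strips})\\
$a_e$, $J_v$ & $\partial f/\partial\ell_e$, contribution of $C_v$ to $J$ (Sect.~\ref{sec:deriv})\\
$\Omega_{ee'}$ & signed adjacency matrix of the edges (Sect.~\ref{sec:deriv})\\
$d(\xi)$, $L(\xi)$, $\Lambda$ & quantities measuring degeneration (Sect.~\ref{sec:determ})
\end{tabular}

\medskip
\noindent The letters $c,C$ denote positive constants that may change from line to line.

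\section{Preliminaries on triangulations}\label{sec:prelim}

\subsection{The flip chain}\label{sec:flip}

For $n\geq4$, let $\T_n$ be the set of triangulations of the sphere with vertices labeled $1,\ldots,n$, up to orientation-preserving homeomorphisms. An element of $\T_n$ has $3n-6$ edges. An automorphism of a planar map fixing three vertices is trivial, so the labels $1,2,3$ already remove all symmetries.

If $e$ lies between two distinct triangles of $T$, we write $T^e$ for the result of flipping $e$, and we keep the name $e$ for the new edge. Otherwise $T^e=T$. The mapping $(T,e)\mapsto(T^e,e)$ is an involution, so the flip chain on $\T_n$ is reversible for the uniform measure. Its Dirichlet form is
$$\mathcal E(u)=\frac1{2(3n-6)}\,\E_n\Big[\sum_e\big(u(T^e)-u(T)\big)^2\Big].$$
Forgetting the labels gives a reversible chain on isomorphism classes, and
\begin{equation}\label{gap}
\gamma_n=\inf\frac{\mathcal E(u)}{\Var(u)},
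\end{equation}
where the infimum is over nonconstant functions on $\T_n$ that do not depend on the labels. The total variation mixing time of this chain is at least $(\gamma_n^{-1}-1)\log2$, see \cite[Section 12.2]{LP}. The chain on rooted triangulations projects onto it, whichever rule is used to orient a flipped root edge, and so it cannot mix faster. Hence only the first assertion of Theorem \ref{main} needs a proof.

Up to isomorphism, a uniform element of $\T_n$ has the same law as a uniform rooted triangulation. We will use two known facts about this law. First, the diameter divided by $n^{1/4}$ is tight \cite{LG13}. Secondly, the root degree in a Boltzmann triangulation has an exponential tail \cite[Section 7]{CLG}. Conditioning on the size and a union bound cost only a polynomial factor. So there is a constant $K_0$ such that the maximal degree $D(T)$ satisfies
\begin{equation}\label{degree}
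\P_n\big(D(T)>K_0\log n\big)\leq Cn^{-10}.
\end{equation}

\subsection{Triangulations with a boundary}\label{sec:count}

Let $t_{m,p}$ be the number of triangulations with a simple boundary of length $p$ and $m$ inner vertices, rooted on the boundary. By convention $t_{0,1}=0$ and $t_{0,2}=1$, the latter counting the trivial triangulation that glues the two sides of a $2$-gon. Set $\rho=12\sqrt3$ and $Z(p)=\sum_m\rho^{-m}t_{m,p}$. From \cite{Kri}, see \cite[Section 2.1]{CLG}, we have for $m\geq1$,
\begin{equation}\label{enum}
t_{m,p}=4^{m-1}\,\frac{p\,(2p)!\,(2p+3m-5)!!}{(p!)^2\,m!\,(2p+m-1)!!},\qquad\quad
\frac{12}\rho+2\sum_{k\geq0}12^{-k}Z(k+1)=1.
\end{equation}
Moreover $t_{m,1}\asymp\rho^mm^{-5/2}$, and there are $t_{n-1,1}$ rooted triangulations of the sphere with $n$ vertices. The number of triangulations with $n$ vertices, three of which are marked $1,2,3$, is thus
\begin{equation}\label{Mn}
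M_n:=\frac{\#\T_n}{(n-3)!}=\frac{n!}{(n-3)!}\,\frac{t_{n-1,1}}{6n-12}\asymp\rho^nn^{-1/2}.
\end{equation}

\begin{lemma}\label{tbar}
Set $\bar t_{m,p}=\rho^{-m}12^{-p}t_{m,p}$. For $1\leq m\leq m'$ and $p\geq1$,
$$\bar t_{m,p}\leq C\,(m'/m)^{5/2}\,\bar t_{m',p},\qquad\quad\sum_{p\geq1}\bar t_{m,p}\leq C\,m^{-7/4}.$$
\end{lemma}

\begin{proof}
Computing $t_{m,j+1}/t_{m,j}$ from \eqref{enum}, we get
$$\bar t_{m,p}=\bar t_{m,1}\ \prod_{j=1}^{p-1}\frac{2j+1}{2j}\ \prod_{j=1}^{p-1}\Big(1-\frac{4j+6}{3(2j+m+1)}\Big).$$
The last product increases with $m$, which gives the first bound. The formula also shows that $\bar t_{m,p}\leq Cm^{-5/2}\sqrt p\,\exp(-cp^2/(p+m))$, which gives the second one.
\end{proof}

\section{The conformal structure of a triangulation}\label{sec:conf}

\subsection{Gluing strips}\label{sec:strips}

Throughout Section \ref{sec:conf}, we fix $T\in\T_n$ and positive numbers $\ell=(\ell_e)$. Let $\Gamma$ be the dual graph of $T$. Its vertices have degree $3$ and will be called \emph{nodes}. We use the same name for an edge of $T$ and for its dual edge, so that $e$ can be flipped if and only if it is not a loop of $\Gamma$.

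For each edge $e$, take the strip $S_e=[0,\ell_e]\times\R$ and identify $[0,\ell_e]\times\{0\}$ with the edge $e$ of $\Gamma$. Around the face of $\Gamma$ that corresponds to a vertex $v$ of $T$, glue the successive half-strips along their vertical sides. They form a half-cylinder $C_v$ of circumference $P_v$, which we complete into a disk by adding a point at infinity. The flat coordinate $w=x+iy$ is defined up to $w\mapsto\pm w+\mathrm{const}$. Together with the charts $w^{2/3}$ at the nodes and $\exp(2\pi iw/P_v)$ in $C_v$, it defines a Riemann surface of genus $0$. We identify this surface with $\C\cup\{\infty\}$ as in the introduction, $z_v$ being the center of $C_v$.

We draw $T$ on the surface by taking the line $\{\ell_e/2\}\times\R$ as the edge $e$. The shape of each triangle then depends only on the variables $\ell_e$ of its three sides.

If $e$ is not a loop of $\Gamma$, the construction makes sense with $\ell_e=0$, and it then gives the same surface for $T$ and for $T^e$. Furthermore, $(z_1,\ldots,z_n)$ is continuous as $\ell_e\downarrow0$. This is part of the classical theorem stating that the construction is a homeomorphism from the space of metric ribbon graphs onto $\mathcal M_{0,n}\times(0,\infty)^n$, see \cite[Section 2]{Kon} and \cite{Loo}.

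\subsection{Derivatives of the cross-ratio}\label{sec:deriv}

Multiplying $\ell_e$ by $t$ amounts to applying $x+iy\mapsto tx+iy$ in $S_e$. This mapping has Beltrami coefficient $(t-1)/(t+1)$, which has modulus less than $1$ whenever $\operatorname{Re}t>0$. By the Ahlfors--Bers theorem \cite{AB}, $f$ extends to a holomorphic function on $\{\operatorname{Re}\ell_e>0\hbox{ for all }e\}$ with values in $\C\backslash\{0,1\}$. The first variation of $f$ under a Beltrami coefficient $\mu$ is $\int\mu q$, with $q$ as in \eqref{defJ}, see \cite[Chapter V]{Ahl}. Hence
\begin{equation}\label{ae}
a_e:=\frac{\partial f}{\partial\ell_e}=\frac1{2\ell_e}\int_{S_e}Q\,\dd x\,\dd y=\frac12\int_\R Q(x+iy)\,\dd y\qquad\hbox{for every }x\in[0,\ell_e].
\end{equation}
Here $Q$ is a single-valued function, which is holomorphic away from the nodes and is $O(|w|^{-2/3})$ at a node. It decays exponentially in each cylinder, because $q$ has at most simple poles. So $J<\infty$, and the last equality in \eqref{ae} follows from Cauchy's theorem.

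The three half-edges at a node are cyclically ordered. Let $\Omega_{ee'}$ be the number of half-edges of $e$ whose clockwise successor belongs to $e'$, minus the number of those whose counterclockwise successor belongs to $e'$. Call a \emph{neck} a cycle of length $2$ in $\Gamma$ that does not bound a face. The following properties are immediate.
\begin{enumerate}
\item[(i)] $\Omega$ is antisymmetric, its rows sum to $0$, and the row of a loop vanishes.
\item[(ii)] Flipping $e$ changes the sign of the row of $e$.
\item[(iii)] If $\Omega_{ee'}\neq0$, then $\{e,e'\}$ is either a path through three distinct nodes or a neck. In the latter case $|\Omega_{ee'}|=2$.
\end{enumerate}

\begin{lemma}\label{bilinear}
We have $J=\sum_{e,e'}\Omega_{ee'}\Im(\bar a_ea_{e'})$.
\end{lemma}

\begin{proof}
Three vertical rays start from each node. For such a ray $r$, let $b_r(y)$ be the integral of $Q$, with respect to length, over the part of $r$ at distance more than $y$ from the node, and set $b_r=b_r(0)$. Let $U$ be the primitive of $Q$ in $S_e$ such that $U(\pm i\infty)=\pm ia_e$. Then
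$$\int_{S_e}|Q|^2\,\dd x\,\dd y=\frac12\Im\oint_{\partial S_e}\bar U\,\dd U.$$
The right side of $S_e$ consists of an upper ray $r$, on which $U=i(a_e-b_r(y))$, and a lower ray $r'$, on which $U=-i(a_e-b_{r'}(|y|))$. Its contribution to $\oint\bar U\,\dd U$ is therefore
$$\bar a_e(b_r-b_{r'})+\int_0^\infty\overline{b_r(y)}\,\dd b_r(y)-\int_0^\infty\overline{b_{r'}(y)}\,\dd b_{r'}(y).$$
The left side is treated in the same way after a rotation by $\pi$. When we sum over all strips, every ray occurs once as an upper ray and once as a lower ray, so the integrals cancel.

Consider a node with edges $e_1,e_2,e_3$ in counterclockwise order, and let $b_j$ correspond to the ray opposite to $e_j$. By \eqref{ae}, $2a_{e_1}=b_2+b_3$, and similarly for the cyclic permutations. The remaining term for $e_1$ at this node is $\bar a_{e_1}(b_2-b_3)=2\bar a_{e_1}(a_{e_3}-a_{e_2})$. The lemma follows by summing over half-edges.
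\end{proof}

We also need to bound the derivatives in terms of $J$. Set $J_v=\int_{C_v}|Q|^2\,\dd x\,\dd y$. The boundary of $C_v$ consists of $\deg(v)$ \emph{sides}, and each edge of $\Gamma$ has two sides. We write $v(s)$ for the vertex to which the side $s$ belongs.

\begin{lemma}\label{trace}
One can assign numbers $I_s\geq0$ to the sides in such a way that
$$|a_e|\leq\sum_{s\ \mathrm{side\ of}\ e}\Big(\frac{P_{v(s)}}{\ell_e}\,I_s\Big)^{1/4},\qquad\quad\sum_{s:\,v(s)=v}I_s\leq J_v^2.$$
Moreover, $\sum_e\ell_e|a_e|^2\leq2\sum_vP_vJ_v$.
\end{lemma}

\begin{proof}
In $C_v$, set $\beta_v(w)=\int_0^\infty Q(w+iy)\,\dd y=\sum_{k\geq1}c_k\,e^{2\pi ikw/P_v}$. Since $|\beta_v'|=|Q|$, we have $J_v=\pi\sum k|c_k|^2$. By the Cauchy--Schwarz inequality and the bound $\sum_{0<j<m}1/(j(m-j))\leq1$,
$$\frac1{P_v}\int_0^{P_v}|\beta_v(x)|^4\,\dd x=\sum_m\Big|\sum_jc_jc_{m-j}\Big|^2\leq\Big(\sum_kk|c_k|^2\Big)^2\leq J_v^2.$$
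Take $I_s=P_v^{-1}\int_s|\beta_v|^4\,\dd x$, with $v=v(s)$. By \eqref{ae}, $2a_e$ is the sum of the mean values of $\beta_{v(s)}$ over the two sides $s$ of $e$, and H\"older's inequality gives the first bound. Finally $\ell_e|a_e|^2\leq2\sum_s(P_{v(s)}\,\ell_e\,I_s)^{1/2}$, and we apply the Cauchy--Schwarz inequality around each vertex.
\end{proof}

\subsection{Two deterministic estimates}\label{sec:determ}

Let $\ell_{\min}$ and $\ell_{\max}$ be the smallest and the largest of the $\ell_e$. We set
$$\Lambda=1+\log\frac{\ell_{\max}}{\ell_{\min}},\qquad d(\xi)=\min(|\xi|,|\xi-1|),\qquad L(\xi)=1+\big|\log|\xi|\big|+\big|\log|\xi-1|\big|.$$
An elementary estimate of the integral gives $\int|q|\leq C\,d(f)L(f)$, so that, by \eqref{ae},
\begin{equation}\label{crude}
|a_e|\leq C\,\frac{d(f)L(f)}{\ell_e}.
\end{equation}
The next two lemmas are proved in Appendices A and B. Their constants are universal.

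\begin{lemma}\label{ring}
If $\tau$ is a connected set of edges of $\Gamma$ that contains the boundaries of $C_1,\ldots,C_4$, then $L(f)\leq C\,\Lambda\,\#\tau$.
\end{lemma}

Say that a neck is \emph{balanced} if it has two of the points $z_1,\ldots,z_4$ on each side.

\begin{lemma}\label{short}
There is $\kappa\in(0,1)$ with the following property. Let $F$ be an edge of $\Gamma$ that is not a loop, or a path through three distinct nodes, or a neck that is not balanced. If the edges of $F$ have length at most $r$ and all other edges have length at least $R\geq r$, then
$$|a_e|\leq C\,\frac{d(f)L(f)}{\ell_e}\,\Big(\frac rR\Big)^\kappa\qquad\hbox{for }e\in F.$$
\end{lemma}

\section{The energy of the cross-ratio}\label{sec:energy}

This section is devoted to Theorem \ref{energy}, which follows at once from the next two statements. Let $\nu_n$ be the expected number of necks that separate $\{z_1,z_4\}$ from $\{z_2,z_3\}$.

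\begin{lemma}\label{necks}
We have $\nu_n\leq Cn^{-1/2}$.
\end{lemma}

\begin{proof}
The two nodes of a neck correspond to two triangles that form an annulus between two loops of $T$. Each loop bounds a triangulation of the $1$-gon. Summing over the number $k$ of vertices on the side of $\{z_1,z_4\}$, we get
$$\nu_n\,\#\T_n=(n-4)!\sum_{k=2}^{n-2}k(k-1)\,t_{k-1,1}\ (n-k)(n-k-1)\,t_{n-k-1,1}.$$
The sum is at most $C\rho^n\sum_kk^{-1/2}(n-k)^{-1/2}\leq C\rho^n$, and we conclude by \eqref{Mn}.
\end{proof}

\begin{proposition}\label{stokes}
For every nonnegative measurable $\lambda$, $\ \E_n[\lambda(f)J]\leq4\nu_n\int_\C\lambda$.
\end{proposition}

\begin{proof}
It suffices to consider a smooth function $\lambda$ with compact support in $\C\backslash\{0,1\}$ and integral $1$. In this proof, constants may depend on $n$ and $\lambda$. We can choose a smooth real $1$-form $\theta$ on $\C\backslash\{0\}$ such that $\dd\theta$ is $\lambda$ times the area form, $\theta$ vanishes near $1$ and $\infty$, and $\theta=-\frac1{2\pi}\dd\arg\xi$ near $0$. For $T\in\T_n$, write $f^*\theta=\sum_e\theta_e\,\dd\ell_e$. By \eqref{crude} and Lemma \ref{ring},
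\begin{equation}\label{theta}
|\theta_e|\leq C\,\frac{|a_e|}{d(f)}\leq C\,\frac{L(f)}{\ell_e}\leq C\,\frac\Lambda{\ell_e}.
\end{equation}
Set $|\ell|=\sum_e\ell_e$, and consider the vector field $X$ with components
$$X^e=e^{-|\ell|}\sum_{e'}\Omega_{ee'}\,\theta_{e'}.$$
We have $\partial_e\theta_{e'}-\partial_{e'}\theta_e=\lambda(f)\Im(\bar a_ea_{e'})$. Property (i) and Lemma \ref{bilinear} thus give
\begin{equation}\label{div}
\operatorname{div}X=e^{-|\ell|}\sum_{e,e'}\Omega_{ee'}\,\partial_e\theta_{e'}=\tfrac12\,e^{-|\ell|}\,\lambda(f)\,J\geq0.
\end{equation}
For $0<\eta<\ve/2$, we apply the divergence theorem in the polyhedron
$$\{\ell:\ \ell_e\geq\eta\hbox{ for all }e,\quad\ell_e+\ell_{e'}\geq\ve\hbox{ for all }e\neq e'\}$$
and we sum over $T\in\T_n$. By \eqref{theta} there is no flux at infinity. If we let $\eta\to0$ and then $\ve\to0$, the sum of the integrals of \eqref{div} increases to $\frac12\#\T_n\,\E_n[\lambda(f)J]$. It remains to study the flux through the two kinds of facets.

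\smallskip
\noindent{\it Step 1. The facets $\{\ell_e=\eta\}$.} If $e$ is a loop of $\Gamma$, then $X^e=0$. Otherwise we pair the facet of $(T,e)$ with that of $(T^e,e)$. Both are parametrized by the other lengths, which range over $[\ve-\eta,\infty)$. As $\eta\to0$, the two functions $f$ on these facets have the same limit, by Section \ref{sec:strips}. They are restrictions of holomorphic functions omitting $0$ and $1$, so by Montel's theorem their derivatives also have the same limits. By (ii), the sum of the two values of $X^e$ tends to $0$ pointwise.

To justify dominated convergence, note that $|\nabla L(\xi)|\leq C/d(\xi)$. For $\ell_e\leq\ve/2$, Lemma \ref{short} with $F=\{e\}$ gives
$$|\partial_e\log L(f)|\leq C\,\ell_e^{-1}(\ell_e/\ve)^\kappa,$$
which is integrable at $0$. So the value of $L(f)$ at $\ell_e=\eta$ is at most $C$ times its value at $\ell_e=\ve/2$. By \eqref{theta}, $X^e$ is then bounded by an integrable function that does not depend on $\eta$. The total flux through these facets tends to $0$ as $\eta\to0$.

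\smallskip
\noindent{\it Step 2. The facets $\{\ell_e+\ell_{e'}=\ve\}$.} On such a facet, the minimum $R$ of the other lengths satisfies $R\geq\max(\ell_e,\ell_{e'})\geq\ve/2$. Up to sign, the flux is the integral of $X^e+X^{e'}$ with respect to $\dd\ell_e\prod_{h\neq e,e'}\dd\ell_h$. By \eqref{theta}, the terms involving $\theta_h$ with $h\notin\{e,e'\}$ contribute $O(\ve\log^2\ve)$. We are left with
\begin{equation}\label{corner}
\Omega_{ee'}\int e^{-|\ell|}\,(\theta_{e'}-\theta_e)\ \dd\ell_e\prod_{h\neq e,e'}\dd\ell_h,
\end{equation}
and we may assume that $\Omega_{ee'}\neq0$. On the facet we have
\begin{equation}\label{theta2}
|\theta_e|\leq C\Lambda\,\ell_e^{-1}(\ell_e/\ve)^\kappa,
\end{equation}
by Lemma \ref{short} if $\ell_e\leq\ve/2$ and by \eqref{theta} otherwise. The same holds for $e'$. We can therefore let $\eta\to0$ in \eqref{corner}, so that $\ell_e$ ranges over $(0,\ve)$.

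Suppose that $\{e,e'\}$ is not a balanced neck. By (iii), Lemma \ref{short} applies to $F=\{e,e'\}$ and gives $|\theta_e|\leq C\Lambda\ell_e^{-1}(\ve/R)^\kappa$. Taking the geometric mean with \eqref{theta2}, we get $|\theta_e|\leq C\Lambda\ell_e^{-1}(\ell_e/R)^{\kappa/2}$. Hence \eqref{corner} tends to $0$ as $\ve\to0$.

\smallskip
\noindent{\it Step 3. Balanced necks.} Suppose now that $\{e,e'\}$ is a balanced neck. By \eqref{theta2}, the region $\{R<\sqrt\ve\}$ contributes $O(\sqrt\ve\,|\log\ve|)$ to \eqref{corner}. Fix the other lengths with $R\geq\sqrt\ve$. On one side of the neck, the points at flat distance between $\ve$ and $R/2$ from it form an annulus of modulus at least $c|\log\ve|$ (see Appendix B). So, for small $\ve$, $f$ is uniformly close to $0$, $1$ or $\infty$, according to whether the neck leaves $z_4$ with $z_1$, $z_2$ or $z_3$. In the last two cases $\theta$ vanishes.

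Consider the first case. The neck is a circle of length $\ve$. As $\ell_e$ goes from $0$ to $\ve$, the two surfaces bounded by this circle do not change, and they are glued with a relative rotation that makes one full turn. The resulting loop in the moduli space is the Dehn twist about a curve surrounding $z_1$ and $z_4$. So $f$ describes a closed curve winding once around $0$, and the integral of $f^*\theta$ along the segment is $\pm1$. Since $|\ell|$ is constant on the segment and $|\Omega_{ee'}|=2$, the absolute value of \eqref{corner} is at most $2+o(1)$.

Summing over all facets, we obtain $\frac12\#\T_n\,\E_n[\lambda(f)J]\leq2\nu_n\#\T_n$.
\end{proof}

\section{Disks cut out by a Brownian path}\label{sec:disks}

Our aim in this section is to prove Theorem \ref{bubbles}. We first check that all triangles are small, so that a Brownian path is well approximated by the triangles it visits. We then show that these triangles can cut out a disk that has a small diameter and contains a positive fraction of the vertices. Finally we change the contents of this disk.

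\subsection{The size of the triangles}

\begin{lemma}\label{mesh}
The maximal chordal diameter of a triangle of $T$ tends to $0$ in probability under $\P_n$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{ring} to the union of the boundaries of the $C_v$, where $v$ runs over geodesics of $T$ from vertex $1$ to vertices $2,3,4$. By the facts recalled in Section \ref{sec:flip}, and since $\Lambda\leq C\log n$ with probability tending to $1$, we have $\P_n(L(f)\leq n^{1/3})\to1$. The function $\lambda=d^{-2}\mathbf 1_{\{L\leq n^{1/3}\}}$ has integral $O(n^{1/3})$. Theorem \ref{energy} thus gives
$$\P_n\big(J/d(f)^2\leq n^{-1/7}\big)\longrightarrow1.$$
From \eqref{defJ}, we have $|q|\geq c\,d(f)\,(1+|z|^2)^{-2}|\dd z|^2$. Hence the spherical derivative $z^\#=|\dd z/\dd w|/(1+|z|^2)$ satisfies $\int(z^\#)^4\,\dd x\,\dd y\leq CJ/d(f)^2$. By Morrey's inequality, the part $\{0\leq y\leq P_v\}$ of $C_v$ has chordal diameter at most $CP_v^{1/2}(J/d(f)^2)^{1/4}$. As $P_v\leq D(T)\ell_{\max}$, the maximum of these diameters tends to $0$ in probability.

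The part $\{y>P_v\}$ of $C_v$ is then bounded by a Jordan curve of small diameter, and its complement contains two of the points $0,1,\infty$. So it is small too. Finally, each triangle is covered by three closed disks $C_v$ that have a node in common.
\end{proof}

\subsection{Peeling along Brownian motion}

Given $(T,\ell)$ under $\P_N$, let $B$ be a Brownian motion on the sphere started at $z_1$. We view $B$ modulo time change, so that its law depends only on the conformal structure and on the starting point. We explore $T$ by first revealing all triangles incident to vertex $1$, and then each further triangle at the time when $B$ hits it. The lengths of the three edges of a triangle are revealed with it. Since $B$ does not hit the vertices, triangles are revealed one at a time, and each is entered through a side.

The components of the complement of the union of the closed revealed triangles are called \emph{holes}. A hole with perimeter $p$ is filled in by a nontrivial triangulation of the $p$-gon, whose number of inner vertices is the \emph{volume} of the hole. When a triangle is revealed in such a hole, there are two cases. Either its third vertex is new and the perimeter becomes $p+1$, or this vertex lies on the boundary and the hole splits into two parts whose perimeters add up to $p+1$. A part with perimeter $2$ may be trivial.

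Say that the exploration \emph{succeeds} if, at some step, a hole $O$ containing $z_2$ and $z_3$ splits into a hole $H$ containing $z_2$ and a hole $H'$ containing $z_3$. In that case, the \emph{exterior} $\mathcal X$ of $H$ consists of the triangles outside $H$ with their gluing and their lengths, the marks $1$ and $3$, and the ordered list of the triangles revealed so far. We write $|\mathcal X|$ for its number of vertices and $p(\mathcal X)$ for the perimeter of $H$. The next lemma is the form of the spatial Markov property that we need.

\begin{lemma}\label{markov}
There is a measure $\Pi$, which does not depend on $N$, such that the law of $\mathcal X$ under $\P_N$, restricted to the event of success, is
$$M_N^{-1}\ m\,t_{m,p(\mathcal X)}\ \mathbf 1_{\{m\geq1\}}\ \Pi(\dd\mathcal X),\qquad\hbox{where }m=N-|\mathcal X|.$$
\end{lemma}

\begin{proof}
The law of $B$ until it leaves the revealed region depends only on the conformal structure of the interior of this region. This structure is determined by the revealed triangles, their gluing and their lengths. Hence the conditional probability, given $(T,\ell)$, that the exploration begins with a given list of triangles does not depend on how the holes left by this list are filled in. Now each triangulation with three marked vertices has probability $M_N^{-1}$, the lengths are independent, and there are $m\,t_{m,p}$ ways of filling in $H$ with $m$ inner vertices, one of which is marked $2$.
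\end{proof}

\begin{lemma}\label{volume}
For every $\eta>0$ there is $\delta>0$ such that, for all large $N$,
$$\P_N(\hbox{the exploration succeeds and $H$ has volume at most }\delta N)\leq\eta.$$
\end{lemma}

\begin{proof}
The exploration does not depend on the positions of the labels $2$ and $3$. Among all holes with volume at most $\eta N/4$ that ever appear, the maximal ones are disjoint. The probability that $z_2$ and $z_3$ lie in the same one is at most $\eta/2$. Taking $\delta\leq\eta/8$, we may therefore restrict our attention to the case where $H'$ has volume at least $\eta N/8$.

We bound the probability of this case by counting. Vertex $1$ is incident to at least one edge that is not a loop, and opening such an edge gives a triangulation of the $2$-gon. It thus suffices to sum over triangulations of the $2$-gon with $N-2$ inner vertices, two of which are marked, and to divide by $M_N$. We start the exploration from the $2$-gon, revealing the triangles at vertex $1$ one by one according to a fixed rule.

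Let us follow a nested sequence of holes, and count only the steps that take place in the current one. Give each possible exterior of the current hole a weight $\rho^{-1}$ per vertex, times the probability that the exploration picks the corresponding sides, averaged over the lengths. As in the proof of Lemma \ref{markov}, this probability depends only on the exterior. Let $W_j(p)$ be the total weight after $j$ steps of the exteriors of a hole with perimeter $p$, with $W_j(0)=0$. Then
$$W_{j+1}(p)\leq\rho^{-1}W_j(p-1)+2\sum_{k\geq0}Z(k+1)\,W_j(p+k).$$
By \eqref{enum}, there is a random walk with jumps $+1$ with probability $12/\rho=1/\sqrt3$, and $-k$ with probability $2\cdot12^{-k}Z(k+1)$ for $k\geq0$. So $12^p\sum_jW_j(p)\leq C\,\mathcal G(2,p)$, where $\mathcal G$ is the Green function of this walk killed when it leaves $\{1,2,\ldots\}$. By time reversal, $\mathcal G(1,p)$ is the expected number of weak ascending ladder times at height $p-1$, which is at most $\sqrt3$. Therefore $\mathcal G(2,p)\leq\sqrt3\,\mathcal G(1,p)\leq3$.

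We now sum over the perimeters $p,p'$ and the volumes $m,m'$ of $H$ and $H'$, noting that $m'$ is determined by $m$ and the exterior of $O$. The probability under consideration is at most
$$\frac{C\rho^N}{M_N}\,\Big(\sum_{m\leq\delta N}\sum_pm\,\bar t_{m,p}\Big)\Big(\sum_{p'}\ \max_{\eta N/8\leq m'\leq N}m'\,\bar t_{m',p'}\Big)\leq C_\eta\,N^{1/2}\,(\delta N)^{1/4}\,N^{-3/4},$$
by \eqref{Mn} and Lemma \ref{tbar}. This is $C_\eta\delta^{1/4}$, which is less than $\eta/2$ if $\delta$ is small.
\end{proof}

\begin{lemma}\label{smallhole}
For every $\ve>0$, there are $b,\eta>0$ such that the following holds. If all triangles have chordal diameter at most $\eta$, then, with conditional probability at least $b$ given $(T,\ell)$, the exploration succeeds and $H\subset\{|z-1|<\ve\}$.
\end{lemma}

\begin{proof}
Recall that $(z_1,z_2,z_3)=(0,1,\infty)$. Fix a smooth path $\psi:[0,1]\to\C\backslash\{1\}$ starting from $0$, with a single double point $\psi(s_0)=\psi(t_0)$, where $0<s_0<t_0<1$. We require that the crossing be transversal, and that the loop $\psi([s_0,t_0])$ surround $1$ and lie in $\{|z-1|<\ve/2\}$. With a probability $b>0$ depending only on $\psi$ and $\eta$, an initial part of $B$ can be parametrized by $[0,1]$ so as to stay within distance $\eta$ of $\psi$. We argue on this event, with $\eta$ small.

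The triangles met by this part of $B$ avoid $z_2$ and $z_3$. Those incident to $z_1$ leave $z_2$ and $z_3$ in the same hole, whereas $B([0,1])$ disconnects them. So the exploration succeeds at some time $t\leq1$.

The triangle revealed at time $t$ has its third vertex $v$ on the boundary of $O$. This vertex belongs to a previously revealed triangle, which contains $B_s$ for some $s\leq t$. Form a closed curve by following $B$ from time $s$ to time $t$, crossing the new triangle to $v$, and returning to $B_s$ inside the old triangle. This curve meets $O$ only along a crosscut, which separates $H$ from $H'$. Since $\infty\in H'$, it has winding number $\pm1$ around every point of $H$.

On the other hand, the curve stays within distance $C\eta$ of $\psi([s,t])$, and $|\psi(s)-\psi(t)|\leq C\eta$. So $(s,t)$ is close either to the diagonal or to $(s_0,t_0)$. The first case is impossible, because the curve winds around $1$. In the second case the curve lies in $\{|z-1|<\ve\}$, and then so does $H$.
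\end{proof}

\subsection{Refilling a hole}

\begin{proposition}\label{refill}
Let $\alpha,\ve>0$, $K\geq1$ and $i\in\{1,2,3\}$. There is $c>0$ such that the following holds for all large $N$, every integer $k\in[N/K,KN]$ and every event $\mathcal A$ with $\P_N(\mathcal A)\geq\alpha$. With $\P_{N+k}$-probability at least $c$, the pair $(T,\ell)$ with its marks $1,2,3$ is obtained from an element of $\mathcal A$ by changing the filling of a hole that lies in the $\ve$-cap at $z_i$. Vertex $i$ is an inner vertex of both fillings.
\end{proposition}

\begin{proof}
By symmetry, take $i=2$. By Lemmas \ref{mesh} and \ref{smallhole}, there is $b>0$ such that, with $\P_N$-probability at least $\alpha b/2$, the event $\mathcal A$ holds, the exploration succeeds and $H$ lies in the $\ve$-cap at $z_2$. By Lemma \ref{volume}, there is $\delta>0$ such that, with probability at least $\alpha b/4$, in addition $H$ has volume $m\geq\delta N$.

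Let $\mathcal B$ be the set of exteriors for which this last event has positive conditional probability. Then $\P_N(\mathcal X\in\mathcal B)\geq\alpha b/4$. By Lemma \ref{markov}, the density on $\mathcal B$ of the law of $\mathcal X$ under $\P_{N+k}$ with respect to its law under $\P_N$ is
$$\frac{M_N}{M_{N+k}}\,\frac{(m+k)\,t_{m+k,p}}{m\,t_{m,p}}\ \geq\ c\,\Big(\frac m{m+k}\Big)^{3/2}\ \geq\ c\,\Big(\frac\delta{\delta+K}\Big)^{3/2},$$
where we used \eqref{Mn} and Lemma \ref{tbar}. So $\P_{N+k}(\mathcal X\in\mathcal B)$ is bounded below.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bubbles}]
We may assume that the $\alpha_i$ are positive and that $\ve$ is small. Suppose that we refill a hole contained in the $\ve'$-cap at $z_i$, as in Proposition \ref{refill}. The conformal structure outside the hole does not change. So the old and the new coordinates are related, outside the closed cap, by an injective holomorphic mapping that omits $z_i$ and fixes the other two marked points. After sending $z_i$ to $\infty$, Koebe's distortion theorem shows that such mappings converge to the identity as $\ve'\to0$, locally uniformly away from $z_i$. We can thus fix $\ve'$ so that the new hole always lies in the $\ve/3$-cap at $z_i$, and the points of the other two $\ve$-caps move by less than $\ve/3$.

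Set $k_i=\lceil\alpha_in\rceil$. Start from size $n-k_1-k_2-k_3$, with $\mathcal A$ the whole space. Apply Proposition \ref{refill} successively for $i=1,2,3$, with $\ve'$ and $k=k_i$, taking each time for $\mathcal A$ the event produced by the previous application. We obtain an event whose $\P_n$-probability is bounded below. The $i$-th application places at least $k_i$ vertices in the $\ve/3$-cap at $z_i$, and the later ones leave them in the $\ve$-cap.
\end{proof}

\section{The spectral gap}\label{sec:gap}

We now prove Theorem \ref{main} by constructing a test function for \eqref{gap}. It is enough to consider large values of $n$. For distinct vertices $i,i',j,j'$, set
$$f_{ii'jj'}=\frac{(z_i-z_{i'})(z_j-z_{j'})}{(z_i-z_j)(z_{i'}-z_{j'})}.$$
These quantities are invariant under M\"obius transformations, and $f_{1423}=f$. Fix a smooth function $g:\C\to[0,1]$ that equals $1$ on $\{|\xi|\leq1/4\}$ and $0$ on $\{|\xi|\geq1/2\}$. For an integer $k\geq2$ to be chosen in Step 1, we define
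$$G(T,\ell)=\max_{I,I'}\ \min_{i\neq i'\in I,\ j\neq j'\in I'}g(f_{ii'jj'}),$$
where the maximum is over all partitions of $\{1,\ldots,2k\}$ into two sets $I,I'$ of size $k$. Informally, $G$ tests whether the first $2k$ vertices form two well separated groups of equal size. Set $u(T)=\E_n[G\mid T]$, and let $\bar G$ and $\bar u$ be the averages of $G$ and $u$ over all permutations of the labels. Our test function is $\bar u$.

\medskip
\noindent{\it Step 1. The variance of $\bar G$.} Consider the three $\ve$-caps at $0,1,\infty$. If $z_i,z_{i'}$ belong to one cap and $z_j,z_{j'}$ to the union of the other two, then $|f_{ii'jj'}|\leq C\ve$. Fix $\ve$ such that $C\ve\leq1/4$. Note that $\bar G$ is the mean value of $G$ when its $2k$ vertices are sampled uniformly without replacement.

If $k$ of the sampled vertices fall in the first cap and $k$ in the second one, then $G=1$. So, on the event of Theorem \ref{bubbles} with parameters $(\frac12-\eta,\frac12-\eta,0)$,
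\begin{equation}\label{two}
\bar G\geq\binom{2k}k\Big(\frac12-\eta\Big)^{2k}-o(1).
\end{equation}

Suppose now that all sampled vertices fall in the caps, and that each cap receives fewer than $k$ of them. For any partition $(I,I')$, each of the two sets meets at least two caps. Hence some cap contains both an $i\in I$ and a $j\in I'$, and there are $i'\in I$ and $j'\in I'$ outside this cap. Then $|f_{ii'jj'}|=1/|f_{iji'j'}|\geq4$. It follows that $G=0$. So, on the event of Theorem \ref{bubbles} with all parameters equal to $\frac13-\eta$,
\begin{equation}\label{three}
\bar G\leq6k\eta+3\,\P\big(\mathrm{Bin}(2k,\tfrac13+2\eta)\geq k\big)+o(1).
\end{equation}

For $\eta=0$, the main term in \eqref{two} is of order $k^{-1/2}$, and the one in \eqref{three} is exponentially small in $k$. We fix $k$ large and then $\eta>0$ small, so that the former exceeds the latter. Both events have probability bounded below, and therefore
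\begin{equation}\label{varG}
\liminf_{n\to\infty}\Var(\bar G)>0.
\end{equation}

\medskip
\noindent{\it Step 2. Averaging over the lengths.} The function $G$ is locally Lipschitz in $\ell$, and $|\partial_eG|$ is bounded by a sum of boundedly many terms $|\nabla g(f_{ii'jj'})|\,|\partial_ef_{ii'jj'}|$. Since the labels are exchangeable, it is enough in the estimates below to treat the term $\lambda(f)^{1/2}|a_e|$, where $\lambda=|\nabla g|^2$.

The exponential distribution satisfies the Poincar\'e inequality $\Var(\varphi(\ell))\leq\E[\ell\,\varphi'(\ell)^2]$, which expresses the fact that the Laguerre operator has spectral gap $1$. We apply its product form, conditionally on $T$, to $\chi G$, where $\chi=\min\{1,(10\log n+1-\ell_{\max})^+\}$. We have $\P_n(\chi<1)\leq3n^{-9}$. On the event $\{\chi>0,\,D(T)\leq K_0\log n\}$, all $P_v$ are at most $C\log^2n$. From \eqref{degree}, the last assertion of Lemma \ref{trace} and Theorem \ref{energy}, we get
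$$\E_n[(G-u)^2]\leq C\log^2n\ \E_n[\lambda(f)J]+Cn^{-8}\longrightarrow0.$$
By Jensen's inequality, $\E_n[(\bar G-\bar u)^2]\to0$ as well, and \eqref{varG} gives
\begin{equation}\label{varu}
\liminf_{n\to\infty}\Var(\bar u)>0.
\end{equation}

\medskip
\noindent{\it Step 3. The Dirichlet form.} Suppose that $e$ can be flipped. Let $u_0(T,e)$ be the mean value of $G$ when $\ell_e=0$ and the other lengths are exponential. By Section \ref{sec:strips}, $u_0(T,e)=u_0(T^e,e)$ and $G$ is continuous as $\ell_e\downarrow0$. Since $\int_0^\infty e^{-t}\int_0^t|\varphi'(s)|\,\dd s\,\dd t=\int_0^\infty e^{-s}|\varphi'(s)|\,\dd s$, we have
$$|u(T)-u_0(T,e)|\leq A(T,e):=\min\big\{1,\ \E_n[\,|\partial_eG|\mid T]\big\}.$$
Using the involution $(T,e)\mapsto(T^e,e)$, we obtain
\begin{equation}\label{dir}
\mathcal E(u)\leq\frac2{3n-6}\,\E_n\Big[\sum_eA(T,e)^2\Big].
\end{equation}

If $s$ is a side of $e$ and $v=v(s)$, then $P_v$ is at most $2\ell_e$ plus a variable that is independent of $\ell_e$ and has mean at most $\deg(v)$. Hence $\E_n[(P_v/\ell_e)^{1/2}\mid T]\leq C\sqrt{\deg(v)}$. By Lemma \ref{trace} and two applications of the Cauchy--Schwarz inequality,
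\begin{align*}
\sum_e\E_n\big[\lambda(f)^{1/2}|a_e|\,\big|\,T\big]^2&\leq C\sum_v\sqrt{\deg(v)}\ \E_n\Big[\lambda(f)\sum_{s:\,v(s)=v}I_s^{1/2}\,\Big|\,T\Big]\\
&\leq C\sum_v\deg(v)\,\E_n[\lambda(f)J_v\mid T]\ \leq\ C\,D(T)\,\E_n[\lambda(f)J\mid T].
\end{align*}
We use this bound in \eqref{dir} when $D(T)\leq K_0\log n$, and the bound $A\leq1$ otherwise. By \eqref{degree}, Theorem \ref{energy} and the convexity of $\mathcal E$,
$$\mathcal E(\bar u)\leq\mathcal E(u)\leq C\,\frac{\log n}{n^{3/2}}.$$
Together with \eqref{varu} and \eqref{gap}, this proves Theorem \ref{main}.\hfill$\square$

\medskip
\rem The logarithm comes only from replacing $\deg(v)$ by $D(T)$ in Step 3. A bound of order $n^{-1/2}$ on $\E_n[\lambda(f)\sum_v\deg(v)J_v]$ would remove it. We have not proved such a bound.

\section*{Appendix A. Proof of Lemma \ref{ring}.}

We may assume that $L(f)$ is large. Then one of the annuli $\{|f|<|z|<1\}$, $\{|f-1|<|z-1|<1\}$, $\{1<|z|<|f|\}$ has modulus at least $cL(f)$. Each of its concentric circles separates two of the points $z_1,\ldots,z_4$ from the other two. Such a circle meets the connected set $\tau\cup C_1\cup\cdots\cup C_4$, and it cannot lie in the interior of a single $C_i$. So it meets $\tau$. By the length--area inequality, it suffices to find a metric $\sigma|\dd w|$ of area at most $C\Lambda\#\tau$ in which all these circles have length at least $1/6$.

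For $e\in\tau$, let $\sigma_e(w)=(\ell_{\min}+\min(|w|,|w-\ell_e|))^{-1}$ on the rectangle $[0,\ell_e]\times[-\ell_e,\ell_e]\subset S_e$, and $\sigma_e=0$ elsewhere. For a node $o$ of $\tau$, let $\sigma_o=1/\ell_{\min}$ on the open flat ball of radius $\ell_{\min}/2$ centered at $o$, and $\sigma_o=0$ elsewhere. This ball consists of three half-disks and is a topological disk. Let $\sigma$ be the maximum of all these functions. Its area is at most $C\Lambda\#\tau$.

Suppose that one of our circles meets $e\in\tau$ at a point whose distance along $e$ to the nearest endpoint $o$ is $r$. The circle cannot stay in a topological disk that contains none of the $z_i$. If $r\leq\ell_{\min}/4$, it must leave the ball around $o$, and its length is at least $1/4$. Otherwise it must leave the flat disk of radius $r$ centered at the meeting point. On this disk $\sigma_e\geq1/(6r)$, so the length is at least $1/6$.\hfill$\square$

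\section*{Appendix B. Proof of Lemma \ref{short}.}

By \eqref{ae} and the bound $\int|q|\leq Cd(f)L(f)$, it suffices to prove that
\begin{equation}\label{appB}
\int_{S_e}|q|\leq C\,(r/R)^\kappa\int|q|.
\end{equation}
We may assume that $r/R$ is small, and we set $h=\sqrt{rR}$.

On the boundary of each cylinder, the arcs and points that belong to $F$ are separated by edges of length at least $R$. The open flat $R/2$-neighborhood of $F$ is therefore a disk if $F$ is an edge or a path, and an annulus if $F$ is a neck. It contains none of the points $z_v$. For $r\leq t<R/2$, the level set at distance $t$ from $F$ has length at most $Ct$. Hence the region between the distances $t$ and $R/2$, taken on one side if $F$ is a neck, is an annulus of modulus at least $c\log(R/2t)$. This holds for every neck, balanced or not, as was used in Section \ref{sec:energy}.

Let $V$ be the open $R/2$-neighborhood of $F$ and let $V'$ be its closed $2h$-neighborhood. If $F$ is a neck, we add to both sets the side of $F$ that contains at most one of $z_1,\ldots,z_4$. In all cases $V$ is a disk, $V\backslash V'$ has modulus at least $c\log(R/r)$, and $q$ has at most one pole in $V$, which is simple and lies in $V'$.

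Choose a conformal coordinate $\zeta$ mapping $V$ onto the unit disk. We take $\zeta=0$ at the pole if there is one, and at some point of $V'$ otherwise. By Gr\"otzsch's inequality \cite[Chapter III]{Ahl}, $V'\subset\{|\zeta|\leq s\}$ with $s=C(r/R)^\kappa$, for some universal $\kappa\in(0,1/2]$. Write $q=\varphi(\zeta)\,\dd\zeta^2$. The function $|\zeta\varphi(\zeta)|$ is subharmonic, so its circle averages increase with the radius, and
$$\int_{V'}|q|\leq s\int_V|q|.$$

The set $S_e\backslash V'$ is contained in one or two half-strips $\{|y|>h\}$, each of which lies in a cylinder of circumference at least $R$. At a point of such a half-strip, $|Q|$ is bounded by its mean value over the flat disk of radius $h$. Integrating this bound, we get
$$\int_{S_e\backslash V'}|q|\leq C\,\frac{\ell_e}h\int|q|\leq C\,(r/R)^{1/2}\int|q|.$$
The last two displays give \eqref{appB}.\hfill$\square$

\end{document}
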